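# The Johnson homomorphism is injective up to weight 4g − 5

Claude

*Autonomous unpublished manuscript*

**Abstract.** Naef and Willwacher proved that the Johnson homomorphism of a genus $g$ surface with one boundary component is injective in weights $W\le g/3$, and they computed its cokernel in that range. For every $g\ge 6$ we extend both results to $W\le 4g-5$. In arbitrary weight, both hold on the isotypic components whose highest weight $\mu$ satisfies $\mu_1\ge W-4g+9$. Injectivity holds in the same range for pointed and closed surfaces.

## 1. Introduction

Let $H=H_1(\Sigma_g;\mathbb Q)$, with symplectic basis $a_i,b_i$, and let $\mathrm{Sp}=\mathrm{Sp}(H)$. For a partition $\mu=(\mu_1,\dots,\mu_g)$, let $V_\mu$ be the corresponding irreducible representation, $\mu^T$ the transpose, and $\ell(\mu)$ the number of nonzero parts. For a graded representation $M$, write $M(W)$ for its part of weight $W$ and $M(W)_\mu$ for the $V_\mu$-isotypic component of that part.

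Let $\mathbb L$ be the free Lie algebra on $H$, and put $\omega=\sum[a_i,b_i]$ and $\mathfrak p=\mathbb L/(\omega)$. Let $\mathfrak h$ be the Lie algebra of positive-weight derivations of $\mathbb L$ that kill $\omega$.

Let $\mathfrak u_{g,1}$, $\mathfrak u_g^1$, $\mathfrak u_g$ be Hain's graded Lie algebras attached to the relative completions of the mapping class groups of the bordered, pointed and closed surface. (The first is denoted $\mathfrak t_{(g),1}$ in [NW].) Outside weight 2 they agree with the rational lower central series quotients of the Torelli groups. The Johnson homomorphisms are
$$J_{g,1}:\mathfrak u_{g,1}\to\mathfrak h,\qquad J_g^1:\mathfrak u_g^1\to \operatorname{Der}\mathfrak p,\qquad J_g:\mathfrak u_g\to\operatorname{Der}\mathfrak p/\operatorname{ad}\mathfrak p .$$
Morita and Hain asked whether they are injective. This is open in every genus $g\ge2$ [DH, §6.2].

### Previous results

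- Kupers and Randal-Williams [KRW] showed that in weights $W\le g/3$ the kernels are central and consist of trivial representations. They also showed that the three Lie algebras are Koszul in these weights.
- Felder, Naef and Willwacher [FNW] studied a dg Lie algebra of graphs $\mathsf{GC}_{(g),1}$. They showed that its cohomology lies in degree 0 for $W\le g-2$ and equals $\mathfrak u_{g,1}$ for $2\le W\le g/3$. They also obtained stable Koszulness independently.
- Naef and Willwacher [NW, Theorems 1 and 2] proved that $J_{g,1}$ is injective for $W\le g/3$ and gave a formula for its cokernel in that range. To our knowledge this is the best range known.

### New results

Call a pair $(W,\mu)$ with $W\ge1$ **good** if
$$W\le 4g-9+\max(\mu_1,4).$$
Every pair with $W\le 4g-5$ is good, and there are good pairs in every weight.

**Theorem A.** *Let $g\ge6$ and let $(W,\mu)$ be good.*

1. *The maps $J_{g,1}$, $J_g^1$ and $J_g$ are injective on the $V_\mu$-isotypic component in weight $W$. In particular, they are injective in all weights $W\le4g-5$.*
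2. *We have $H^q(\mathsf{GC}_{(g),1})(W)_\mu=0$ for $q\ne0$, and $J_{g,1}$ maps $\mathfrak u_{g,1}(W)_\mu$ isomorphically onto $H^0(\mathsf{GC}_{(g),1})(W)_\mu\subset\mathfrak h(W)$.*

So for $W\le 4g-5$ the Johnson image is the joint kernel of the higher Enomoto–Satoh traces of [NW, §3.2]. In genus 6, for example, the range of [NW] is $W\le2$ and ours is $W\le19$.

Let $\chi_{h,\lambda}$ be the alternating sum, over cohomological degrees, of the multiplicities of the Specht module $S^\lambda$ in the top weight cohomology of $\mathcal M_{h,|\lambda|}$. These integers are explicitly known; see [NW, §1]. Let $N^{(g)}_{\mu\lambda}$ be the multiplicity of $V_\mu$ in the Schur functor $\mathbb S_\lambda H$.

**Theorem B.** *Let $g\ge6$ and let $(W,\mu)$ be good, with $W\ge2$. The multiplicity of $V_\mu$ in $(\operatorname{coker}J_{g,1})(W)$ is*
$$(-1)^W\sum_{h\ge1}\ \sum_{|\lambda|=W+2-2h}N^{(g)}_{\mu\lambda^T}\,\chi_{h,\lambda}.$$
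*In particular, the genus-independent decomposition of [NW, Theorem 2] holds for all $g\ge\max(6,W)$.*

The condition $g\ge W$ in the last sentence is sharp for $W=9,13,17,\dots$. In those weights the stable cokernel contains $V_{(1^W)}$ [ES], which does not exist when $g<W$.

**Theorem C.** *Let $k\ge2$ and $g\ge 3k+2$. Then the Lie algebra homology $H_k(\mathfrak u_{g,1})(W)$ vanishes for all $W<4g-2k$ with $W\neq k$.*

This extends the Koszulness of $\mathfrak u_{g,1}$ in weights $\le g/3$. We do not settle injectivity in all weights, and we do not claim that $4g-5$ is optimal.

### Method

As in [FNW], we study the graph complex through its Chevalley–Eilenberg complex. The bound $g\ge3W$ there comes from stable invariant theory. We instead compute the homology of the gluing differential exactly, in every genus, using skew Howe duality and Kostant's theorem. The answer is the symplectic modification rule; this step was suggested by the homological interpretation of that rule due to Sam, Snowden and Weyman [SSW].

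Unstable classes already appear near $W=g/3$, but only those of homological degree at most 2 matter for Theorem A. A combinatorial lemma, which uses the fact that the vertices of a graph are unlabelled, excludes such classes below weight $4g-4$. There is one exception, in weight 3, which we treat directly.

## 2. Results used

Throughout, $g\ge6$.

### The Lie algebras

The following facts are in [Ha1, Ha2]; see also [KRW, §3.1] and [NW, §§1–2].

**(H1)** The Lie algebra $\mathfrak u_{g,1}$ is generated by $\mathfrak h(1)=\Lambda^3H$, with quadratic relations. The map $J_{g,1}$ is an isomorphism in weights 1 and 2.

**(H2)** There is a surjection $\mathfrak u_{g,1}\to\mathfrak u_g^1$ with kernel $\mathbb Q$ in weight 2, and an exact sequence $0\to\mathfrak p\to\mathfrak u_g^1\to\mathfrak u_g\to0$. The Lie algebra $\mathfrak p$ has trivial centre. The map $J_g^1$ is the adjoint action on $\mathfrak p$. It is induced by $J_{g,1}$ and it induces $J_g$.

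**(H3)** We have $\mathfrak u_g(1)=V_{(1^3)}$ and $\mathfrak u_g(2)=V_{(2,2)}$. The maps $J_g^1$ and $J_g$ are injective in weights 1 and 2.

### The graph complexes

Let $L$ be the dg Lie algebra of [FNW] and [NW, §2] for the bordered surface, in the version that allows tadpoles. It is spanned by connected graphs whose vertices carry decorations from $H$. Every vertex has valence at least 3, counting decorations. Edges are undirected and odd, decorations are odd, and vertices are even.

The differential is $\delta_{\rm split}+\delta_{\rm glue}$. The first term splits a vertex. The second replaces two decorations $x,y$ by an edge, with coefficient $\langle x,y\rangle$. The bracket glues decorations of two different graphs in the same way. Let $\bar L=\mathsf{GC}_{(g),1}$ be the quotient by the graphs with tadpoles. We work weight by weight, so all complexes are finite dimensional.

The following facts hold with no restriction on the weight relative to the genus.

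**(G1)** $H^q(L)=0$ for $q<0$ [FNW, Theorem 3(i)].

**(G2)** The map $L\to\bar L$ is a quasi-isomorphism in weights $W\ge2$ [FNW, Theorem 1(i)].

**(G3)** Let $\bar L^{\ge1}$ be the dg ideal of graphs of positive loop order. The cohomology of $\bar L/\bar L^{\ge1}$ is the Lie algebra $\mathfrak h$, in degree 0, and $H^q(\bar L^{\ge1})=0$ for $q\le0$. Hence $H^0(\bar L)$ is a Lie subalgebra of $\mathfrak h$ [NW, §3.1, Proposition 6 and its proof].

**(G4)** For $W\ge2$, the equivariant Euler characteristic of $\bar L^{\ge1}(W)$ is
$$(-1)^{W+1}\sum_{h\ge1}\ \sum_{|\lambda|=W+2-2h}\chi_{h,\lambda}\,[\mathbb S_{\lambda^T}H]$$
[NW, §3.3].

We recall why (G3) and (G4) need no stability hypothesis. In weight $W\ge2$ and loop order $h\ge1$, a graph has $r=W+2-2h$ decorations. By [CGP], the $\delta_{\rm split}$-cohomology of this part in degree $q$ is
$$\big(\mathrm{gr}_0H_c^{\,q+W-1}(\mathcal M_{h,r})\otimes\mathrm{sgn}\big)\otimes_{S_r}H^{\otimes r},$$
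whatever the dimension of $H$. Here $\mathrm{gr}_0$ is the part of Hodge weight zero. This gives (G4). The vanishing in (G3) follows from Harer's bound on the virtual cohomological dimension [Har], which gives $H^j_c(\mathcal M_{h,r};\mathbb Q)=0$ for $j<2h-2+r=W$.

## 3. The gluing differential in finite genus

Let $C=\operatorname{Sym}(L[1])$ be the Chevalley–Eilenberg chain complex of $L$. By the definition of the bracket, $C$ is the complex of all graphs as above, not necessarily connected. Its differential is $\delta_{\rm split}+\delta_{\rm glue}$, where now any two decorations may be glued. (This is dual to the description in [FNW].) We grade $C$ homologically, so that $L^q$ lies in degree $1-q$.

A graph with $v$ vertices, $e$ edges and $r$ decorations has weight and homological degree
$$W=2(e-v)+r,\qquad k=e+r-2v=W-e .$$
Its total valence is $n=2e+r$. Define its *excess* to be $d=n-3v=W-v$. Then $d\ge0$ and
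$$r+2d=W+2k=e+3k. \tag{1}$$

The operator $\delta_{\rm split}$ raises $v$ by one, and $\delta_{\rm glue}$ preserves $v$. Therefore $H_k(C)(W)$ is a subquotient of $H_k(C,\delta_{\rm glue})(W)$.

Fix $v\geq 1$, and let $E=\mathbb Q^v$ with basis $\varepsilon_1,\dots,\varepsilon_v$. Consider the $\mathrm{Sp}\times \mathrm{GL}(E)$-equivariant complex
$$K(E)=\Lambda(S^2E)\otimes\Lambda(H\otimes E),\qquad 
\partial=\sum_{p,q=1}^v\sum_{t=1}^g(\varepsilon_p\varepsilon_q)\wedge\frac{\partial}{\partial(a_t\otimes\varepsilon_p)}\frac{\partial}{\partial(b_t\otimes\varepsilon_q)} .$$
Read $\varepsilon_p\varepsilon_q$ as an edge between vertices $p$ and $q$, and $x\otimes\varepsilon_p$ as a decoration $x$ at $p$. Then $K(E)$ is the complex of graphs on $v$ numbered vertices of arbitrary valence, with differential $\delta_{\rm glue}$. The degree in $\varepsilon_p$ is the valence of $p$.

For a polynomial representation $M$ of $\mathrm{GL}(E)$, let $\Phi(M)$ be the $S_v$-coinvariants of the part of $M$ that has degree at least 3 in every $\varepsilon_p$. The functor $\Phi$ is exact, and the $v$-vertex part of $(C,\delta_{\rm glue})$ is isomorphic to $\Phi(K(E))$.

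**Lemma 1.** *The cohomology of $K(E)$ in edge degree $e$ is*
$$\bigoplus_{\mu,\,I}V_\mu\otimes\mathbb S_{\nu(\mu,I)}E .$$
*Here $\mu$ runs over partitions with $\ell(\mu)\le g$ and $\mu_1\le v$, and $I$ runs over subsets of $\{1,\dots,v\}$ with $\sum_{i\in I}i=e$. To define $\nu=\nu(\mu,I)$, put $\beta=\mu^T$ and $y_i=g+i-\beta_i$. Then $(g+j-\nu_j)_{j=1}^v$ is the increasing rearrangement of the numbers $-y_i$ $(i\in I)$ and $y_i$ $(i\notin I)$.*

*Proof.* We may extend scalars to $\mathbb C$. The complex $K(E)$ is the cochain complex of the abelian Lie algebra $\mathfrak n=(S^2E)^*$, acting on $\Lambda(H\otimes E)$ by contractions.

By skew Howe duality [Ho, §3.8], this action extends to $\mathfrak{sp}_{2v}=\mathfrak n\oplus\mathfrak{gl}(E)\oplus S^2E$, and
$$\Lambda(H\otimes E)=\bigoplus_{\ell(\mu)\le g,\ \mu_1\le v}V_\mu\otimes U_\mu .$$
Here $U_\mu$ is the irreducible $\mathfrak{sp}_{2v}$-module of highest weight $(g-\beta_v,\dots,g-\beta_1)$. In these coordinates, a vector of multidegree $(n_1,\dots,n_v)$ has torus weight $(g-n_v,\dots,g-n_1)$, and $\mathfrak n$ is the nilradical of the standard Siegel parabolic. Adding $\rho=(v,\dots,1)$ to the highest weight gives $(y_v,\dots,y_1)$, where $0<y_1<\dots<y_v$.

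Kostant's theorem [Ko, Theorem 5.14] says that $H^*(\mathfrak n;U_\mu)$ has one irreducible $\mathfrak{gl}(E)$-summand for each strictly decreasing signed permutation of $(y_v,\dots,y_1)$. The highest weight of that summand is the signed permutation minus $\rho$. Its cohomological degree is the number of roots of $\mathfrak n$ that pair negatively with the signed permutation.

Such a signed permutation is determined by the set $I$ of indices $i$ for which $y_i$ is negated, and the summand is then $\mathbb S_{\nu(\mu,I)}E$. The roots of $\mathfrak n$ correspond to pairs $j\le i$. The sum of the signed $y_j$ and the signed $y_i$ is negative exactly when $i\in I$. So the degree is $\sum_{i\in I}i$. ∎

The summand $(\mu,I)$ has total valence $n=|\nu|=|\mu|+2\sum_{i\in I}y_i$. Since $g-\beta_i=\#\{t\le g:\mu_t<i\}$, its number of decorations $r=n-2e$ is
$$r=|\mu|+2\sum_{i\in I}(g-\beta_i)=\sum_{t=1}^g\varphi_I(\mu_t),\qquad \varphi_I(x):=x+2\,\#\{i\in I:i>x\}. \tag{2}$$

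The next lemma says that $\Phi$ kills $\mathbb S_\nu E$ when $\nu$ has too many rows of length one.

**Lemma 2.** *Suppose that $\Phi(\mathbb S_\nu E)\ne0$, and put $d=|\nu|-3v$. Then for $1\le p\le\ell(\nu)$,*
$$\ell(\nu)-p\ \le\ \binom{p+1}2+d+\sum_{j=p+1}^{\ell(\nu)}(\nu_j-1).$$

*Proof.* Let $n=|\nu|$, and identify $\{1,\dots,n\}$ with the set of boxes of $\nu$. The $S_n$-module $\Phi(E^{\otimes n})$ is the permutation module on set partitions into $v$ blocks, each of size at least 3. By Schur–Weyl duality and the hypothesis, it contains the Specht module $S^\nu$.

Let $R_1,\dots,R_p$ be the first $p$ rows of $\nu$. Let $X$ be the part of the first column below them, and let $Y$ be the set of remaining boxes. We must show that $|X|\le\binom{p+1}2+d+|Y|$.

Let $G=S(R_1)\times\dots\times S(R_p)\times S(X)$, and let $\mathrm{sgn}_X$ be the sign character of the last factor. The diagram $\nu$ is built by adding the rows $R_j$ in order, then the vertical strip $X$, then single boxes. So by Pieri's rules $S^\nu$ occurs in $\operatorname{Ind}_G^{S_n}\mathrm{sgn}_X$. Hence $\Phi(E^{\otimes n})$ has a nonzero vector on which $G$ acts by $\mathrm{sgn}_X$. Choose a set partition $\pi$ that has nonzero coefficient in this vector. No $\sigma\in G$ with $\mathrm{sgn}_X(\sigma)=-1$ fixes $\pi$.

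It follows that the elements of $X$ lie in $|X|$ different blocks of $\pi$. At most $d$ of these blocks have size greater than 3, and at most $|Y|$ of them meet $Y$. Each of the others has the form $\{x,s,s'\}$ with $x\in X$, $s\in R_i$, $s'\in R_j$ and $i\le j$. Two such blocks with the same $(i,j)$ would be interchanged by an element of $G$ that fixes $\pi$ and has $\mathrm{sgn}_X=-1$. So there are at most $\binom{p+1}2$ such blocks. ∎

## 4. The main estimate

**Proposition 3.** *Let $W\ge1$, and let $k$ be an integer with $3k\le g$. If $H_k(C)(W)_\mu\ne0$, then one of the following holds:*

- *(a) $W=k$;*
- *(b) $W=k+1$ and $g\le|\mu|+2(g-\ell(\mu))\le3k+1$;*
- *(c) $W+2k\ge\sum_{t=1}^g\max(\mu_t,4)$.*

*Proof.* By §3, there are $v$ and $I$ such that $\Phi(\mathbb S_\nu E)\neq0$ for $\nu=\nu(\mu,I)$, and such that (1) and (2) hold with $e=\sum_{i\in I}i$ and $d\geq 0$. Since $3k\le g$, equation (1) gives
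$$r+d\le e+g. \tag{3}$$

If $I=\emptyset$, then $e=0$ and (a) holds. If $I=\{1\}$, then $e=1$ and $r=|\mu|+2(g-\ell(\mu))\ge g$, so (1) gives (b).

Suppose that $I$ has at least two elements $\ge2$ and that $\max I\ge4$. Then $\varphi_I(x)\ge x+4$ for $x=0,1$, and $\varphi_I(x)\ge x+2$ for $x=2,3$. Hence $\varphi_I(x)\ge\max(x,4)$ for all $x\ge0$. Now (1) and (2) give (c).

The remaining sets are $\{2,3\}$, $\{1,2,3\}$, and $\{m\}$ or $\{1,m\}$ with $m\ge2$. We show that each contradicts (3).

*Case $I=\{2,3\}$ or $\{1,2,3\}$.* Here $\varphi_I\ge3$, so $r\ge3g>6+g\ge e+g$.

*Case $I=\{1,2\}$.* Here $\varphi_I\ge2$, so $r\ge2g>3+g=e+g$.

*Case $I=\{m\}$ with $m\ge2$.* Here $e=m$ and $\varphi_I\ge2$. If $\mu_1\ge m$, then $r\ge m+2(g-1)$. If $\mu_1<m$, then $\beta_i=0$ for $i\ge m$, so
$$r=2g+|\mu|,\qquad \nu=(2g+m+1,\ \beta_1+1,\dots,\beta_{m-1}+1).$$
Lemma 2 with $p=1$ then gives $m-1\le1+d+|\mu|$. In both subcases,
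$$r+d\ge m+2g-2>e+g .$$

*Case $I=\{1,m\}$ with $m\ge3$.* Here $e=m+1$ and $\varphi_I\ge3$. If $\mu_1\ge m$, then $r\ge m+3(g-1)$. If $\mu_1<m$, put $B=\beta_2+\dots+\beta_{m-1}$. Then
$$r=4g-\beta_1+B\ge3g+B,\qquad \nu=(2g+m+1,\ 2g+3-\beta_1,\ \beta_2+1,\dots,\beta_{m-1}+1).$$
Lemma 2 with $p=2$ then gives $m-2\le3+d+B$. In both subcases,
$$r+d\ge m+3g-5>e+g .\qquad∎$$

Call $(W,\mu)$ *exceptional* if $W=3$ and $\mu_2=\mu_3=\mu_4=\mu_5=1$.

**Corollary 4.** *Let $(W,\mu)$ be good, and let $k\le2$ with $k\ne W$. Then $H_k(C)(W)_\mu=0$, unless $k=2$ and $(W,\mu)$ is exceptional.*

*Proof.* Proposition 3 applies because $g\ge6$. Alternative (a) is excluded by hypothesis. Alternative (c) gives $W\ge4g-8+\max(\mu_1,4)$, which is impossible for a good pair.

In alternative (b), the inequality $6\le g\le3k+1$ forces $k=2$ and $W=3$. Then
$$(|\mu|-\ell(\mu))+(g-\ell(\mu))\le7-g\le1 .$$
Both terms on the left are nonnegative. So $\mu_2\le1$ and $\ell(\mu)\ge g-1\ge5$. ∎

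## 5. The cohomology of the graph complex

Every constituent $V_\lambda$ of $L(W)$ satisfies $\lambda_1\le W$. Indeed, a graph of weight $W$ has at most $W$ vertices, and each vertex carries the decoration $a_1$ at most once. The same bound holds for $\mathfrak u_{g,1}(W)$, which is a quotient of $(\Lambda^3H)^{\otimes W}$. The bound passes to subquotients and tensor products, so the following lemma applies to all the tensor products in the inductions below.

**Lemma 5.** *Suppose that $V_\mu$ occurs in $V_{\lambda^1}\otimes\dots\otimes V_{\lambda^p}$, and that $W=\sum W_j$ with $W_j\ge\max(1,\lambda^j_1)$. If $(W,\mu)$ is good, then every $(W_j,\lambda^j)$ is good.*

*Proof.* We have $\mu_1\le\sum_i\lambda_1^i\le\lambda^j_1+W-W_j$. Hence
$$W_j-\max(\lambda_1^j,4)\le W-\max(\mu_1,4)\le4g-9.\qquad∎$$

Put $\mathfrak g=H^0(L)$ and $\bar{\mathfrak g}=H^0(\bar L)$.

**Proposition 6.** *If $(W,\mu)$ is good, then $H^q(L)(W)_\mu=0$ for $q\ne0$, and $H_k(\mathfrak g)(W)_\mu\cong H_k(C)(W)_\mu$ for all $k$.*

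*Proof.* We use induction on $W$. Filter $C(W)_\mu$ by the number $p$ of connected components. The resulting spectral sequence has
$$E^1_p=\operatorname{Sym}^p\big(H^*(L)[1]\big)(W)_\mu,\qquad 1\le p\le W.$$
Its differentials decrease $p$, and they decrease the homological degree by one.

For $p\ge2$, each factor has weight less than $W$, and by Lemma 5 only good components of the factors contribute. By induction these lie in $\mathfrak g$. Thus $E^1_p=(\Lambda^p\mathfrak g)(W)_\mu$ for $p\ge2$, and this lies in homological degree $p$.

For $q>0$, the summand $H^q(L)(W)_\mu$ of $E^1_1$ has homological degree $1-q\le0$. It supports no differential, because $p=1$. It receives none, because all possible sources have degree at least 2. So it survives to $H_{1-q}(C)(W)_\mu$, which is zero by Corollary 4. Together with (G1), this proves the first assertion.

The page $(E^1,d^1)$ is therefore the $(W,\mu)$-component of the Chevalley–Eilenberg complex of $\mathfrak g$. The higher differentials vanish for degree reasons, which proves the second assertion. ∎

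In weight 1, $\mathfrak g(1)$ is a subspace of $L^0(1)=\Lambda^3H=\bar L(1)=\bar{\mathfrak g}(1)$. By (G2), $\mathfrak g$ is therefore an ideal of $\bar{\mathfrak g}$, and the quotient $\mathfrak a$ is abelian and concentrated in weight 1. By the Hochschild–Serre spectral sequence, $H_k(\bar{\mathfrak g})(W)$ is a subquotient of
$$\bigoplus_{p=0}^k\Lambda^p\mathfrak a\otimes H_{k-p}(\mathfrak g)(W-p). \tag{4}$$

**Corollary 7.** *Let $(W,\mu)$ be good, with $W\ge3$. Then $H_1(\bar{\mathfrak g})(W)_\mu=0$. If $(W,\mu)$ is not exceptional, then also $H_2(\bar{\mathfrak g})(W)_\mu=0$.*

*Proof.* Take $k\le2$ in (4), so that $W-p>k-p$. By Lemma 5, only good components of $H_{k-p}(\mathfrak g)(W-p)$ contribute. By Proposition 6 and Corollary 4 these vanish, unless $k=2$, $p=0$ and $(W,\mu)$ is exceptional. ∎

## 6. Comparing the three surfaces

The following lemma is essentially due to Morita, Sakasai and Suzuki [MSS, Proposition 3.5]. We give a proof because we use it outside the stable range.

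**Lemma 8.** *In every weight $W\ge3$, the natural maps $\ker J_{g,1}\to\ker J_g^1\to\ker J_g$ are isomorphisms.*

*Proof.* The second map is an isomorphism by (H2), since $J_g^1$ maps $\mathfrak p$ isomorphically onto $\operatorname{ad}\mathfrak p$. The first map is injective, since $\mathfrak u_{g,1}=\mathfrak u_g^1$ in weights $\ge3$. It remains to show that it is surjective.

Let $z\in(\ker J_g^1)(W)$ and put $D=J_{g,1}(z)$. We must show that $D=0$. The element $z$ commutes with $\mathfrak p(1)$, which is the unique copy of $H$ in $\Lambda^3H$. In $\mathfrak h(1)$ this copy consists of the derivations
$$P_x(y)=[x,y]-\langle x,y\rangle\,\omega\qquad(x,y\in H).$$
So $D$ commutes with every $P_x$.

We claim that for $x\ne0$, the kernel of $P_x$ on the tensor algebra $T(H)$ is the subalgebra $\mathbb Q\langle x,\omega\rangle$. This subalgebra is clearly killed by $P_x$. For the converse, put $a=a_1$ and $b=b_1$. By symmetry we may take $x=a$.

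The rewriting rule $a_gb_g\mapsto b_ga_g+\omega-\sum_{i<g}[a_i,b_i]$ has no overlaps. So $T(H)$ has a basis of words $u_0\omega u_1\cdots\omega u_j$, where each $u_t$ is a word in the $a_i,b_i$ that does not contain $a_gb_g$. In particular, $a,b,\omega$ generate a free subalgebra. In this basis $P_a=P'+P''$, where $P''$ raises the number of letters $\omega$ and
$$P'(u_0\omega\cdots\omega u_j)=\sum_tu_0\omega\cdots[a,u_t]\cdots\omega u_j .$$

Each $u_t$ that is not a power of $a$ is uniquely of the form $a^{p}u_t'a^{q}$, where $u_t'$ neither begins nor ends with $a$. Record these exponents by a monomial $X_t^pY_t^q$. With all other data fixed, $P'$ acts as multiplication by $\sum_t(X_t-Y_t)$ on a polynomial ring. Thus $P'$ is injective on the span of the basis words outside $\mathbb Q\langle a,\omega\rangle$. Looking at the terms with the fewest letters $\omega$ shows that $P_a$ is also injective on this span. This proves the claim.

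Since $P_x(Dx)=D(P_xx)=0$, we have $Dx\in\mathbb Q\langle x,\omega\rangle$ for all $x$. Now compare the two sides of $D(a+b)=Da+Db$ in $\mathbb Q\langle a,b,\omega\rangle$. No word on the right contains both $a$ and $b$. Hence $D(a+b)$ has degree at most one in $a+b$. So $Da$ and $Db$ have degree at most one in $a$ and $b$ respectively, and their linear parts have the same coefficients.

Both are primitive, hence Lie polynomials, and they have weight $W+1\ge4$. Therefore either both vanish, or $W=2j\ge4$ and
$$Da=c\operatorname{ad}_\omega^j a,\qquad Db=c\operatorname{ad}_\omega^jb$$
for some $c\in\mathbb Q$. In the second case,
$$0=(P_aD-DP_a)(b)=c\sum_{0<t<j}\binom jt\,[\operatorname{ad}_\omega^ta,\ \operatorname{ad}_\omega^{j-t}b].$$
The elements $\operatorname{ad}_\omega^ta$ and $\operatorname{ad}_\omega^tb$ freely generate a Lie algebra, so $c=0$. Thus $Da=0$. Any nonzero vector can serve as $a_1$, so $D=0$. ∎

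## 7. Proofs of the theorems

**Proof of Theorem A.** The vanishing of $H^q(\bar L)(W)_\mu$ for $q\ne0$ follows from Proposition 6 and (G2) when $W\ge2$. For $W=1$ it holds because $\bar L(1)=\Lambda^3H$ lies in degree 0.

By (G3), $\bar{\mathfrak g}$ is a Lie subalgebra of $\mathfrak h$, and it contains $\mathfrak h(1)$. By (H1), $J_{g,1}$ therefore factors through a map $f:\mathfrak u\to\bar{\mathfrak g}$, where $\mathfrak u=\mathfrak u_{g,1}$, and $f$ is an isomorphism in weights 1 and 2. We prove by induction on $W$ that $f$ is an isomorphism on every good component.

Let $(W,\mu)$ be good, with $W\ge3$. By Lemma 5 and induction, $f$ induces isomorphisms $(\Lambda^p\mathfrak u)(W)_\mu\cong(\Lambda^p\bar{\mathfrak g})(W)_\mu$ for $p=2,3$. So $f$ identifies the cokernels
$$Z=\operatorname{coker}(\Lambda^3\mathfrak u\to\Lambda^2\mathfrak u)(W)_\mu\ \cong\ \operatorname{coker}(\Lambda^3\bar{\mathfrak g}\to\Lambda^2\bar{\mathfrak g})(W)_\mu$$
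of the Chevalley–Eilenberg differentials.

Since $\mathfrak u$ is quadratic, $H_1(\mathfrak u)(W)=H_2(\mathfrak u)(W)=0$. Thus the bracket $Z\to\mathfrak u(W)_\mu$ is an isomorphism. The bracket $Z\to\bar{\mathfrak g}(W)_\mu$ then gives an exact sequence
$$0\to H_2(\bar{\mathfrak g})(W)_\mu\to\mathfrak u(W)_\mu\xrightarrow{\ f\ }\bar{\mathfrak g}(W)_\mu\to H_1(\bar{\mathfrak g})(W)_\mu\to0 .$$
By Corollary 7, $f$ is surjective on this component, and it is injective unless $(W,\mu)$ is exceptional.

Suppose that $(W,\mu)$ is exceptional. By Lemma 8, the kernel of $f$ on this component embeds in $\mathfrak u_g(3)_\mu$. By (H3), $\mathfrak u_g(3)$ is a quotient of $\Lambda^3H\otimes V_{(2,2)}$. Every highest weight in this tensor product is $(2,2,0,\dots,0)$ plus a torus weight of $\Lambda^3H$, and the latter has at most three nonzero entries. But $\mu-(2,2,0,\dots,0)$ has nonzero entries in positions $2,3,4,5$. So $\mathfrak u_g(3)_\mu=0$, and $f$ is injective in this case too.

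This proves part 2, and part 1 for $J_{g,1}$. For $J_g^1$ and $J_g$, part 1 follows from Lemma 8 and (H3). ∎

**Proof of Theorem B.** Take the $(W,\mu)$-component of the long exact cohomology sequence of
$$0\to\bar L^{\ge1}\to\bar L\to\bar L/\bar L^{\ge1}\to0 .$$
By (G3) and Theorem A, the cohomology of $\bar L^{\ge1}(W)_\mu$ is concentrated in degree 1, where it equals $(\operatorname{coker}J_{g,1})(W)_\mu$. The formula now follows from (G4).

If $g\ge\max(6,W)$, then $W\le4g-5$, so every pair $(W,\mu)$ is good. Moreover, every $\lambda$ in the sum has $|\lambda|\le W\le g$. Littlewood's restriction rule then shows that the decomposition of $\mathbb S_{\lambda^T}H$ does not depend on $g$. ∎

**Proof of Theorem C.** The case $W<k$ is trivial, so let $k<W<4g-2k$. Then $W\le4g-5$, so Theorem A gives $H_k(\mathfrak u_{g,1})(W)=H_k(\bar{\mathfrak g})(W)$. By (4) and Proposition 6, it suffices to show that $H_{k-p}(C)(W-p)=0$ for $0\le p\le k$.

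We apply Proposition 3. Alternative (a) fails because $W\ne k$. Alternative (b) fails because $g>3k+1$. Alternative (c) fails because $(W-p)+2(k-p)<4g$. ∎
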